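\documentclass{article}
\usepackage{fullpage,parskip,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\pL}{\Lambda^{O(1)}}
\newcommand{\wh}{\widehat}

\title{Competitive Routing with Two Copies of Every Vertex}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An operator holds a few copies of every vertex of an undirected $n$-vertex network and sells paths to customers who arrive online. A logarithmic competitive ratio has been known since 1993, but only when all capacities are $\Omega(\log n)$. The same large inventory assumption underlies later work on selling and trading bundles. For constant vertex capacities, the known ratios are polynomial in $n$.

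We give a randomized algorithm with competitive ratio $2^{O(\sqrt{\log n})}$ for every undirected network in which each vertex has capacity at least two. For node-disjoint paths with congestion two in graphs of maximum degree $\Delta$, the ratio is polynomial in $\Delta$ and $\log n$. By known lower bounds, a subpolynomial ratio requires both the second copy and the randomization. The algorithm extends to an incentive compatible mechanism. Its main ingredient is a decomposition of any low-degree graph into nested regions, each of which is either simple or simulates a network of large capacity at vertex congestion two.
\end{abstract}

\section{Introduction}

Consider the operator of a communication network in which router $u$ can carry $w_u$ circuits. Customers arrive one at a time, and each asks for a circuit between two routers. The operator must either refuse or commit to a path at once, and wishes to serve as many customers as possible. In the language of retail, the routers are item types, $w_u$ is the inventory of type $u$, and a customer's menu of bundles consists of all paths between her two terminals.

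Awerbuch, Azar and Plotkin~\cite{AAP} showed that exponential prices are $O(\log n)$-competitive for this task if every capacity is $\Omega(\log n)$. Their method became the standard way to sell bundles online, and the large inventory assumption came with it. Recently Azar, Buchbinder, Levin and Vardi~\cite{ABLV} extended the method to a retailer who also buys from suppliers. They ask whether randomization can remove the assumption, and point out that this has been unresolved for three decades even without suppliers.

We study this question for undirected networks with capacities on the \emph{vertices}. This model includes edge capacities, since an edge can be subdivided by a vertex of the same capacity. It lacks the main tool for online problems with edge capacities, the tree decomposition of R\"acke~\cite{Racke}. Indeed, oblivious routing with vertex capacities can be forced to lose a factor $\Omega(\sqrt n)$~\cite{HKLR}.

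\subsection{Our results}

With capacity $c$, the best ratio we are aware of is $n^{O(1/c)}$~\cite{AAP,AzarRegev}, which is polynomial for every constant $c$. We show that capacity two already allows a ratio of $n^{o(1)}$.

\begin{theorem}[Main Theorem, informal]
For every undirected network with vertex capacities at least two, there is
\begin{itemize}
\item a $2^{O(\sqrt{\log n})}$-competitive randomized algorithm for maximizing the number of customers served. If all capacities equal two and the maximum degree is $\Delta$, there is also one with ratio polynomial in $\Delta$ and $\log n$;
\item a $2^{O(\sqrt{\log n})}\log(2v)$-competitive incentive compatible mechanism for maximizing revenue, when customers have private values in $[1,v]$.
\end{itemize}
The benchmark is the optimal offline fractional solution with the same capacities.
\end{theorem}

Two features of the theorem are necessary for any subpolynomial ratio.
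\begin{enumerate}
\item \emph{The second copy.} If capacity one is allowed, every randomized algorithm has ratio $n^{\Omega(1)}$ on some network~\cite{BFL}.
\item \emph{Randomization.} With capacity $c$, every deterministic algorithm has ratio $n^{\Omega(1/c)}$, already on a line~\cite{AAP}.
\end{enumerate}
Both bounds were proved for edge capacities and carry over by subdivision.

Our theorem concerns undirected networks. It makes no claim about arbitrary bundles or about suppliers. We do not know whether a polylogarithmic ratio is possible for unbounded degrees. Each customer is processed in polynomial time, but we do not claim that the preprocessing of the network is polynomial.

\subsection{Techniques}

Exponential prices select many customers, along paths that use each vertex $O(\log n)$ times. Keeping a small random fraction of these paths does not bring the load down to two, because a long path is still likely to meet an overloaded vertex. We instead arrange that each customer needs only a few scarce resources, and covers the rest of the distance on resources that have many interchangeable copies.

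\paragraph{Reducing the degree:} We fix a subgraph $H$ of degree about $n^{1/h}$, such that every selected path can be replaced by at most $2^h$ connections in $H$, joined by single edges of the network. This step adapts the top-down shortcutting argument of Haeupler, Long, Saranurak and Wang~\cite{HLSW}. We take $h\approx\sqrt{\log n}$. The connections of one customer lie at many different scales of $H$, and she needs all of them. We therefore cannot pick one scale at random and ignore the others.

\paragraph{Manufacturing large capacities:} We contract parts of $H$ with small boundary until all small sets expand. Using the second copy of each vertex, we then reopen the heavier parts as clique minors. This gives a graph in which sets expand up to a size $r$ of our choice, while the degree does not depend on $r$. In that graph we build a \emph{backbone}: a network of switches that approximates the cuts of the contracted graph, and in which every edge consists of at least $\log n$ disjoint lanes. The lanes are found greedily with a matrix potential.

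\paragraph{Serving all scales together:} We repeat the construction inside every contracted part. Backbones at different depths overlap, and one long connection can interfere with very many short ones. However, a short connection interferes with few longer ones. The total number of conflicts is therefore small, and random sampling removes most of them.

\subsection{Related Work}

\paragraph{Online routing with small capacities.}
Polylogarithmic ratios are known for unit edge capacities on trees and meshes~\cite{AGLR,KT} and on expanders~\cite{KR}. In general graphs with edge capacities, they are known when an accepted request may be split over many paths~\cite{CKS}. We need a single path for each request.

\paragraph{Offline routing with constant congestion.}
Chuzhoy~\cite{Chu} gave a polylogarithmic approximation for edge-disjoint paths with constant congestion, and Chuzhoy and Li~\cite{CL} reduced the congestion to two. Chekuri and Ene~\cite{CE} obtained constant congestion for node-disjoint paths. These algorithms decompose the graph according to the complete list of requests, which is not available online. We borrow from~\cite{Chu} the idea of contracting well-linked clusters to minimize a potential. Our Lemma~\ref{lem:lanes} is close in spirit to the work of Rao and Zhou~\cite{RZ} on highly connected graphs, and to the constant-congestion integral concurrent flows of Chalermsook, Chuzhoy, Ene and Li~\cite{CCEL}.

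\paragraph{Vertex capacities.}
The decomposition along sparse vertex cuts that we use goes back to Chekuri, Khanna and Shepherd~\cite{CKS05}. The shortcuts of~\cite{HLSW} have $2^{O(h)}$ steps, but they concern fractional flows and increase congestion by $n^{O(1/h)}$. Our task is to turn such a loss in congestion into a loss in throughput.

\paragraph{Other.}
The two cases in Lemma~\ref{lem:open} follow the construction of grid-like minors by Reed and Wood~\cite{RW}. Minors in expanders, which we need in Lemma~\ref{lem:switch}, were studied in~\cite{KR}. Adding shortcuts to reduce effective resistances is an idea of Anari and Oveis Gharan~\cite{AO}, and matrix concentration was used to find thin subgraphs by Harvey and Olver~\cite{HO}. Random prices are a standard route to incentive compatibility; see~\cite{AAM}.

\section{Preliminaries}

\paragraph{Problem Statement.}
A simple undirected graph $G$ on $n\ge2$ vertices and integer capacities $w_u\ge2$ are known in advance. Customer $i$ presents terminals $s_i,t_i$. The algorithm either rejects her or permanently assigns her an $s_i$--$t_i$ path. At most $w_u$ assigned paths may contain $u$, counting endpoints. The sequence of customers does not depend on the algorithm's random choices.

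A fractional solution sends at most one unit of flow for each customer, and at most $w_u$ units through each vertex $u$. We write $\OPT(w)$ for the maximum total flow. An algorithm is $\alpha$-competitive if it always respects the capacities and serves at least $\OPT(w)/\alpha$ customers in expectation.

In the \emph{unknown valuation setting}, customer $i$ has public terminals and a private value $v_i\in[1,v]$, where $v$ is known. We then compare the revenue with the maximum total value of a fractional solution.

\paragraph{Additional Notation.}
Logarithms are base two. Multigraphs have no loops. We write $\bar S$ for the complement of a vertex set $S$, and $\delta_H(S)$ for the number, or total weight, of edges of $H$ between $S$ and $\bar S$. A \emph{$\psi$-expander} satisfies $\delta(S)\ge\psi\min\{|S|,|\bar S|\}$ for all $S$. For an absolute constant $d_0$, every finite set carries a multigraph of maximum degree at most $d_0$ that is a $1$-expander. We call it a \emph{standard expander}.

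A \emph{separation} $(A,B)$ is a pair of sets that cover all vertices, with no edge between $A\setminus B$ and $B\setminus A$. Its order is $|A\cap B|$. A \emph{model} of $F$ in $H$ assigns disjoint connected \emph{branch sets} of $H$ to the vertices of $F$, so that adjacent vertices receive adjacent sets.

The \emph{double} $\wh H$ of $H$ has two adjacent copies of each vertex, and copies of adjacent vertices are adjacent. We write $\wh U$ for the set of all copies of vertices in $U$. Connected sets of $\wh H$ project to connected sets of $H$. The projections of disjoint sets cover each vertex at most twice.

\paragraph{Known tools.}
Besides textbook results, we use the following. All graphs here have at most $2n$ vertices.

\begin{fact}[Counting cuts~\cite{Karger}]\label{f:cuts}
If the minimum cut has weight $c>0$, then for each integer $a\ge1$ at most $(2n)^{2a}$ cuts have weight at most $ac$. Hence, if each cut of weight $y$ has a bad event of probability at most $2e^{-\gamma y}$, where $\gamma c\ge20\log 2n$, then with probability at least $9/10$ no bad event occurs. In particular, suppose the edges of an unweighted multigraph are kept independently with probability $p\ge160\log(2n)/c$. Then with probability at least $9/10$, every cut is within a factor two of its expectation.
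\end{fact}

\begin{fact}[Routing under a cut condition]\label{f:route}
Let $H$ have $n^{O(1)}$ edges. Consider a multiset of vertex pairs such that every set $S$ separates at most $\lambda\delta_H(S)$ of them. The pairs can be routed fractionally with edge congestion $O(\lambda\log n)$~\cite{LLR}. By randomized rounding~\cite{RT} and online load balancing~\cite{AAFPW}, a deterministic online algorithm routes all of them on single paths with edge congestion $O((1+\lambda)\log^2n)$.
\end{fact}

\begin{fact}[Confluent flows~\cite{Chen}]\label{f:confluent}
Let a multigraph have maximum degree $d$, and let $W$ be a vertex set such that $\delta(S)\ge|S|/\kappa$ whenever $S\cap W=\emptyset$. Then the vertices can be partitioned into connected sets of size $O((1+\kappa d)\log n)$, each containing exactly one vertex of $W$.
\end{fact}

Indeed, by max-flow min-cut, every vertex can send one unit to $W$ with load at most $1+\kappa d$ at each vertex. The main theorem of~\cite{Chen} turns this into a flow along a forest, and increases the maximum load by a factor of at most $1+\ln|W|$.

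\begin{fact}[Rooted cliques~\cite{RS}; see {\cite[Lemma~7]{EW}}]\label{f:root}
Let $Y$ be a vertex set in a graph that has a model of $K_s$ with $s\ge2|Y|$. Suppose that no separation $(A,B)$ of order less than $|Y|$ has $Y\subseteq A$ and a branch set inside $B\setminus A$. Then there is a model of $K_{|Y|}$ with exactly one vertex of $Y$ in each branch set.
\end{fact}

\begin{fact}[Cut-matching game~\cite{KRV}]\label{f:krv}
Suppose that for every bisection of a set of even size we are given a perfect matching across it. Then the union of some $O(\log^2n)$ of these matchings, with repetitions allowed, is a $\frac12$-expander.
\end{fact}

\begin{fact}[\cite{Thomason}]\label{f:dense}
For all sufficiently large $s$, a simple graph with $\nu$ vertices and no model of $K_s$ has at most $s^2\nu$ edges.
\end{fact}

\begin{fact}[Matrix Chernoff bound~\cite{Tropp}]\label{f:matrix}
Let $Y_j$ be independent random symmetric matrices of dimension at most $2n$, with $0\preceq Y_j\preceq RI$ and $\sum_j\mathbb E Y_j\preceq pI$. Then $\sum_jY_j\preceq2pI$ with probability at least $1-2ne^{-p/(3R)}$.
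\end{fact}

\section{The Algorithm}

The formal version of our main theorem is as follows.

\begin{theorem}\label{thm:main}
For every undirected $n$-vertex graph with vertex capacities at least two, the following hold.
\begin{itemize}
\item \textbf{Throughput:} There is a randomized $2^{O(\sqrt{\log n})}$-competitive algorithm. If all capacities equal two and all degrees are at most $\Delta\ge1$, there is a randomized $(\Delta\log 2n)^{O(1)}$-competitive algorithm.
\item \textbf{Unknown valuations:} There is a randomized $2^{O(\sqrt{\log n})}\log(2v)$-competitive mechanism that is incentive compatible for every outcome of its random choices.
\end{itemize}
\end{theorem}

Section~\ref{sec:select} selects customers, Section~\ref{sec:degree} moves their paths into a low-degree subgraph, and Section~\ref{sec:round} reduces the congestion to two. Section~\ref{sec:finish} combines these steps. The structure theorem needed for the third step is proved in Section~\ref{sec:backbone}.

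\subsection{Selecting Customers}\label{sec:select}

Let $K=\lceil\log 2n\rceil+1$. The first step is the pricing rule of~\cite{AAP}.

\begin{lemma}\label{lem:select}
For any positive integers $c_u$, a deterministic online algorithm selects at least $\OPT(c)/3$ customers and a path for each, so that vertex $u$ lies on at most $Kc_u$ paths. The same holds if each customer has an arbitrary family of acceptable paths.
\end{lemma}

\begin{proof}
If $u$ lies on $\ell_u$ selected paths, give it price $x_u=2^{\ell_u/c_u}/(2n)$. Select a customer, together with a cheapest path, if that path costs less than $1$. Vertex $u$ is used only while $\ell_u<c_u\log 2n$, which gives the load bound.

Let $\Phi=\sum_uc_u(x_u-\frac1{2n})$. Initially $\Phi=0$. Since $c_u(2^{1/c_u}-1)\le1$, each selection increases $\Phi$ by less than $1$. So $\Phi\le k$ at the end, where $k$ is the number of selections. At that time every path $P$ of an unselected customer has $\sum_{u\in P}(x_u-\frac1{2n})\ge\frac12$. A fractional solution therefore sends at most $2k$ units for unselected customers, and at most $k$ for selected ones.
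\end{proof}

\subsection{Reducing the Degree}\label{sec:degree}

We allow the two ends of a pair to coincide. A multiset of pairs is \emph{$\lambda$-bounded in $H$} if every vertex is an end of at most $\lambda$ pairs, and every set $S$ separates at most $\lambda\delta_H(S)$ pairs.

\begin{lemma}\label{lem:degree}
For every integer $h\ge1$ there are a number $\kappa=O(hn^{1/h}\log^3n)$, a spanning subgraph $H$ of $G$ with degrees at most $2\kappa$, and a rule that partitions the vertices of any path of $G$ into at most $2^h$ subpaths, with the following property. If a family of paths uses each vertex at most $K$ times, then the pairs of ends of all the subpaths are $K\kappa$-bounded in $H$.
\end{lemma}

\begin{proof}
Let $g=\lceil2n^{1/h}\log n\rceil$ and $T_0=V(G)$. Given $T_j$, we build $T_{j+1}$ starting from the empty set. Suppose some component of $G-T_{j+1}$ has a partition $A,Y,B$ with no $A$--$B$ edge and
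\begin{equation}\label{eq:sparse}
g|Y|<\min\{|T_j\cap A|,|T_j\cap B|\}.
\end{equation}
Then add $Y$, which is nonempty, to $T_{j+1}$ and repeat. Charge $1/g$ to each vertex of $T_j$ on the side that has fewer of them. A vertex is charged at most $\log n$ times. Hence $|T_{j+1}|\le|T_j|/(2n^{1/h})$, and $T_h=\emptyset$.

Fix $j<h$ and a component $C$ of $G-T_{j+1}$, and place two tokens on each vertex of $T_j\cap C$. We claim that the halves of any bisection of the tokens can be matched by paths in $C$ with vertex congestion $2g+2$. Regard the halves as sources and sinks. A cut in this flow problem is a partition $A,Y,B$ of $C$ with no $A$--$B$ edge. Its value is $(2g+2)|Y|$, plus the number of sources in $B$, plus the number of sinks in $A$. Since \eqref{eq:sparse} fails, one of $A\cup Y$ and $B\cup Y$ holds at most $(2g+2)|Y|$ tokens. So the value is at least half the number of tokens, which proves the claim.

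By Fact~\ref{f:krv}, $C$ contains a family of paths with vertex congestion $O(g\log^2n)$, such that each set $S$ separates the ends of at least
\begin{equation}\label{eq:minority}
\min\{|T_j\cap C\cap S|,\ |T_j\cap C\cap\bar S|\}
\end{equation}
of them. Let $H$ consist of the edges of these paths, over all $j$ and $C$. Let $\kappa=O(hg\log^2n)$, with $\kappa\ge1$, bound their total vertex congestion. The sum of \eqref{eq:minority} over all $j$ and $C$ is then at most $\kappa\delta_H(S)$.

We split a path recursively, starting at level $h-1$. A path considered at level $j$ avoids $T_{j+1}$. If it also avoids $T_j$, pass it to level $j-1$. Otherwise, output the subpath from its first to its last vertex in $T_j$, and pass the remaining prefix and suffix to level $j-1$. Nothing remains after level $0$, and fewer than $2^h$ subpaths are output.

Each vertex is an end of at most $K$ subpaths. The ends of a subpath output at level $j$ lie in $T_j\cap C$ for a single component $C$. So $S$ separates at most $K$ times \eqref{eq:minority} of the pairs belonging to $j$ and $C$. Summing proves the lemma.
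\end{proof}

\subsection{Rounding to Congestion Two}\label{sec:round}

An \emph{order} is a list of at most $m$ pairs. To serve it we must provide a vertex set that contains a path for each of its pairs. Our main technical result is the following.

\begin{theorem}\label{thm:round}
Let $H$ be a simple $n$-vertex graph with degrees at most $\Delta\ge1$, and let $m,\lambda\ge1$ be known. Suppose $k$ orders arrive online, and their pairs together are $\lambda$-bounded in $H$. A randomized online algorithm serves at least $k/\big(m\lambda(\Delta\log 2n)^{O(1)}\big)$ orders in expectation, and each vertex belongs to at most two of the sets it provides.
\end{theorem}

From now on let $\Lambda=\max\{\Delta,\lceil\log 2n\rceil,\Lambda_0\}$, where $\Lambda_0$ is a sufficiently large absolute integer. All exponents written $O(1)$ are absolute constants.

\begin{definition}\label{def:backbone}
Let a connected set $U\subseteq V(H)$ be partitioned into connected \emph{clusters}. A \emph{backbone} for this partition consists of the following.
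\begin{itemize}
\item Disjoint connected subsets of $\wh U$, called \emph{blocks}. They are partitioned into \emph{switches}, and any two blocks in a switch are adjacent.
\item A multigraph $N$ on the switches with at most $|U|$ edges, and $\Lambda$ \emph{lanes} for each edge. A lane is a connected union of blocks that includes a block from each end of its edge. All lanes are pairwise disjoint.
\item For each cluster $Z$, a \emph{home} block and an \emph{access set}. The access set is a connected union of clusters that contains $Z$ and the projection of its home.
\end{itemize}
We require two bounds.
\begin{enumerate}
\item[(B1)] Each access set has at most $\pL$ clusters. Each cluster lies in the access sets of at most $\pL$ clusters, and meets the projections of at most $\pL$ blocks.
\item[(B2)] For every set $S$ of switches, the union $U_S$ of the clusters whose home is in $S$ satisfies $\delta_{H[U]}(U_S)\le\pL\delta_N(S)$.
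\end{enumerate}
\end{definition}

\begin{theorem}\label{thm:structure}
Every connected set $U\subseteq V(H)$ with $|U|\ge2$ has a partition into connected clusters $Z$ with $|Z|\le|U|/2$ and $\delta_{H[U]}(Z)\le\pL$, such that either there are at most $\pL$ clusters, or the partition has a backbone.
\end{theorem}

We now deduce Theorem~\ref{thm:round}. Apply Theorem~\ref{thm:structure} to each component of $H$, then to each of its clusters, and so on. Call the resulting sets \emph{regions}. Any two regions are nested or disjoint, and each vertex lies in at most $\Lambda$ of them. A region is \emph{simple} if the first alternative of the theorem applies. A single vertex is also a simple region, with itself as its only cluster.

\paragraph{Planning a pair.}
Every arriving pair is planned deterministically, whether or not its order will be served. First route it in $H$ by Fact~\ref{f:route}. These tentative paths have edge congestion $\lambda\pL$. Assign the pair to the smallest region $U$ that contains its tentative path.

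If $U$ is simple, the \emph{private set} and the \emph{footprint} of the pair are both $U$.

Otherwise, take the clusters containing the two ends, and the switches containing their homes. By (B2) and the congestion of the tentative paths, a set $S$ separates at most $\lambda\pL\delta_N(S)$ of these pairs of switches. So Fact~\ref{f:route} gives each pair, online, a \emph{route} in $N$, with at most $\lambda\pL$ routes on any edge. The private set of the pair is the union of the two access sets. Its footprint consists of the private set and all clusters that meet the projection of any lane of any edge on its route.

Two pairs from different orders \emph{conflict} in either of the following cases:
\begin{enumerate}
\item[(i)] they are assigned to the same region, and the private set of one meets the footprint of the other;
\item[(ii)] they are assigned to different regions, and their footprints meet.
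\end{enumerate}
Two orders conflict if they contain conflicting pairs.

\begin{claim}\label{cl:conflicts}
For some $L=m\lambda\pL$ known in advance, there are at most $kL$ conflicts, and each backbone edge lies on routes of at most $L$ orders.
\end{claim}

\begin{proof}
We have already seen the second statement. For the first, we show that a cluster $Z$ of a region $U$ lies in the footprints of at most $\lambda\pL$ pairs assigned to $U$. If $|U|=1$, this holds because the pairs are $\lambda$-bounded.

If $|U|\ge2$, the tentative path of a pair assigned to $U$ leaves the clusters of both its ends. Hence any one cluster contains an end of at most $\lambda\pL$ such pairs. This settles simple regions. For other regions, together with (B1), it bounds the number of private sets containing $Z$. Moreover, $Z$ meets at most $\pL$ projected blocks, each block is in at most one lane, and the edge of that lane is on at most $\lambda\pL$ routes.

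Charge a conflict of type (i) to the pair whose private set is involved. That set has at most $\pL$ clusters, so each pair is charged at most $\lambda\pL$ times. Charge a conflict of type (ii) to the pair with the smaller region $U'$. There are at most $\Lambda$ choices for the larger region, and the other footprint must include the cluster of that region that contains $U'$. Again each pair is charged at most $\lambda\pL$ times. There are at most $km$ pairs.
\end{proof}

\paragraph{Algorithm 1 (Round).} Upon arrival of an order:
\begin{enumerate}
\item Plan its pairs. Mark the order independently with probability $\pi=1/(4L)$.
\item Reject it if it is unmarked, or if it conflicts with an earlier marked order.
\item Reject it if some edge on its routes lies on routes of at least $\Lambda$ earlier marked orders.
\item Otherwise, reserve one unused lane for each edge on its routes. Provide the union of its private sets and the projections of these lanes.
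\end{enumerate}

\begin{lemma}\label{lem:feasible}
Algorithm 1 connects every pair of every accepted order, and uses each vertex for at most two orders.
\end{lemma}

\begin{proof}
Step 3 ensures that the lanes needed in Step 4 are available. A pair in a simple region receives the whole region, which is connected. For any other pair, list its first home, the lanes along its route, and its second home. Consecutive members of this list contain blocks of a common switch, so their union is connected. Its projection joins the two access sets.

Suppose $u$ is provided to at least two orders. From each of them choose a pair responsible for $u$. These pairs do not conflict, and $u$ is in all their footprints. So they are assigned to the same region, and $u$ is in none of their private sets. Thus they use $u$ through distinct lanes of one backbone. These lanes are disjoint in $\wh H$, so there are at most two of them.
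\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:round}]
In expectation $\pi k$ orders are marked, and at most $\pi^2kL=\pi k/4$ of them are rejected for a conflict. All backbones together have at most $n\Lambda$ edges. So a given marked order fails the test in Step 3 with probability at most
\[
n\Lambda(\pi L)^\Lambda=n\Lambda4^{-\Lambda}\le1/4.
\]
At least $\pi k/2$ orders are therefore accepted in expectation, and Lemma~\ref{lem:feasible} gives feasibility.
\end{proof}

\subsection{General Capacities and Unknown Valuations}\label{sec:finish}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\emph{Capacity two.} Run Lemma~\ref{lem:select} with $c\equiv1$. It selects at least $\OPT(1)/3\ge\OPT(2)/6$ customers. Split each selected path by Lemma~\ref{lem:degree} with $h=\lceil\sqrt{\log n}\rceil$, and pass the pairs of ends to Algorithm 1 as one order. The parameters $m$, $\lambda$ and $\Delta$ are all $2^{O(\sqrt{\log n})}$. Consecutive subpaths are joined by edges of $G$, so the set provided to an order contains an $s_i$--$t_i$ path of $G$. We assign that path.

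For the bound in terms of the degree, take $H=G$ and let each order be the single pair $(s_i,t_i)$. These pairs are $K$-bounded.

\emph{General capacities.} Run one of the following two algorithms, each with probability $1/2$. The first applies Lemma~\ref{lem:select} to the vertices with $w_u\ge K$, using $c_u=\lfloor w_u/K\rfloor$. It is feasible, and it is $6K$-competitive against the part of an optimal flow whose paths use only these vertices.

The remaining flow has value at most $nK$, so it respects the capacities $w'_u=\min\{w_u,nK\}$. The second algorithm replaces $u$ by $\lfloor w'_u/2\rfloor\ge w'_u/3$ twins, and joins all twins of adjacent vertices. A customer accepts any path between twins of her terminals. The new graph has at most $n^2K$ vertices, and carries a third of the remaining flow at unit capacities. Run the capacity-two algorithm on it. Projecting back to $G$ uses $u$ for at most $w_u$ customers.

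\emph{Unknown valuations.} Choose $j$ uniformly from $\{0,\dots,\lfloor\log v\rfloor\}$ in advance. Pass the customers who report a value of at least $2^j$ to the throughput algorithm, and charge $2^j$ to each one served. A customer's report affects only whether she is considered at this fixed price, so reporting the truth is optimal.

Let $\alpha$ be the ratio of the throughput algorithm, and let $f_i$ be the flow of customer $i$ in a fractional solution of maximum value. The expected revenue is at least
\[
\frac1{\alpha\log 2v}\sum_j2^j\sum_{i:\,v_i\ge2^j}f_i\ \ge\ \frac1{2\alpha\log 2v}\sum_iv_if_i.\qedhere
\]
\end{proof}

\section{Constructing the Backbone}\label{sec:backbone}

It remains to prove Theorem~\ref{thm:structure}. Section~\ref{sec:clusters} chooses the clusters. Section~\ref{sec:cells} turns them into a model, in $\wh H$, of a low-degree graph whose small sets expand. Section~\ref{sec:switches} finds the switches in that graph, and Section~\ref{sec:lanes} finds the lanes. Randomness is used in this section only to prove existence.

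Let $r\ge\Lambda^7$ be a power of $\Lambda$ whose exponent is an absolute constant, fixed in Lemma~\ref{lem:switch}. Set
\[
\Gamma=r^{10},\qquad D=r\Gamma.
\]
Without a subscript, $\delta$ refers to $H[U]$. The edges counted by $\delta(Z)$ are the \emph{boundary edges} of $Z$, and their ends in $Z$ are its \emph{boundary vertices}.

\subsection{Clusters}\label{sec:clusters}

Let $f(b)=b\big(1+\frac{\log b}{2\Lambda}\big)$, so that $b\le f(b)\le2b$ for $1\le b\le n^2$. Consider the partitions of $U$ into sets $Z$ with $|Z|\le|U|/2$ and $\delta(Z)\le D$. The partition into single vertices is one of them. Our clusters are the parts of a partition that minimizes $\sum_Zf(\delta(Z))$. The \emph{weight} of a union $S$ of clusters is $\mu(S)=\sum_{Z\subseteq S}\delta(Z)$.

\begin{lemma}\label{lem:clusters}
The clusters are connected and have the following properties.
\begin{enumerate}
\item[(a)] Every union $S$ of clusters satisfies $\delta(S)\ge\min\{D,\ \mu(S)/2,\ \mu(U\setminus S)/2\}$.
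\item[(b)] If two subsets of a cluster $Z$ are each incident with at least $y$ boundary edges of $Z$, then $H[Z]$ has at least $y/(32\Lambda^2)$ vertex-disjoint paths between them.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), assume by symmetry that $0<|S|\le|U|/2$. If $\delta(S)\le D$, we could merge $S$ into one cluster. Minimality gives $\mu(S)\le f(\delta(S))\le2\delta(S)$.

Next split a cluster $Z$ into $A$ and $B$, with $e$ edges between them. Let $b_A$ and $b_B$ count the boundary edges of $Z$ at the two parts. We claim that
\begin{equation}\label{eq:linked}
e\ge\min\{b_A,b_B\}/(16\Lambda).
\end{equation}
Suppose not, with $b_A\le b_B$, and let $b=\delta(Z)$. Then $\delta(A)=b_A+e\le2b/3$ and $\delta(B)=b_B+e\le b$, so the split is allowed. Since $\log(3/2)>1/2$,
\[
f(\delta(A))+f(\delta(B))\le(b+2e)\Big(1+\frac{\log b}{2\Lambda}\Big)-\frac{b_A}{4\Lambda}\le f(b)+4e-\frac{b_A}{4\Lambda}<f(b),
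\]
a contradiction. As $U$ is connected, every component of $H[Z]$ has a boundary edge. So \eqref{eq:linked} implies that $Z$ is connected.

For (b), let $Y$ meet all paths between the two subsets. Let $A$ be the set of vertices reachable from the first subset in $H[Z]-Y$, and let $B=Z\setminus A$. Then $e\le\Lambda|Y|$, $b_A\ge y-\Lambda|Y|$ and $b_B\ge y$. Now \eqref{eq:linked} gives $|Y|\ge y/(32\Lambda^2)$, and Menger's theorem applies.
\end{proof}

If $\mu(U)\le D^2$, there are at most $D^2$ clusters and Theorem~\ref{thm:structure} holds. \textbf{Assume from now on that $\mu(U)>D^2$.}

A cluster $Z$ with $\delta(Z)\ge\Gamma$ can be partitioned into at most $r$ connected \emph{groups}, each incident with between $\Gamma$ and $2\Lambda\Gamma$ boundary edges of $Z$. To see this, root a spanning tree of $Z$. Repeatedly cut off a lowest subtree that is incident with at least $\Gamma$ boundary edges; it is incident with at most $\Lambda\Gamma$. Add the final remainder to an adjacent group. We fix such a partition for each of these clusters.

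\subsection{Cells}\label{sec:cells}

The next lemma is the only place where the second copy of a vertex is needed. We identify each vertex of $H$ with its first copy in $\wh H$.

\begin{lemma}\label{lem:open}
Let $Z$ be a cluster with at least two groups. Let $R\subseteq Z$ be nonempty, with at most $2\Lambda^4$ vertices in each group. Then $\wh Z$ contains disjoint, connected, pairwise adjacent sets that cover $R$, such that each set contains vertices of $R$ from at most one group.
\end{lemma}

\begin{proof}
For every two groups, fix a family of $r^9$ disjoint paths in $H[Z]$ from the boundary vertices of $Z$ in one group to those in the other. Lemma~\ref{lem:clusters}(b) provides them. For every two families, form the bipartite graph on their paths in which intersecting paths are adjacent.

\emph{Case 1: none of these graphs has a model of $K_{2r^2}$.}
By Fact~\ref{f:dense}, each has at most $8r^{13}$ edges. Choose one path from each family, uniformly and independently. Two chosen paths intersect with probability at most $8/r^5$, and there are at most $r^4/8$ pairs of families. So some choice is pairwise disjoint. Take the first copies of the groups, and add the second copy of each chosen path to one of the two groups that it joins. These sets have the required properties.

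\emph{Case 2: one of these graphs has a model of $K_{2r^2}$.}
Place one of its two families in the first copy and the other in the second. Intersecting paths become adjacent, so we get a model of $K_{2r^2}$ in $\wh Z$. Each branch set contains a copy of a boundary vertex. We keep $r^2$ branch sets for which these boundary vertices can be chosen distinct.

Let $k=|R|\le2\Lambda^4r$. Consider the separations $(A,B)$ of $\wh H[\wh Z]$ with $R\subseteq A$ and some branch set inside $B\setminus A$. The separation $(R,\wh Z)$ is one of them. Choose one of minimum order, and put $Y=A\cap B$. Then $1\le|Y|\le k$. The branch sets are connected and pairwise adjacent, so all those that avoid $Y$ lie in $B\setminus A$. There are at least $r^2-k\ge2k$ of them.

Fact~\ref{f:root} applies to these branch sets and $Y$ in $\wh H[B]$. Indeed, a forbidden separation $(A',B')$ would give the separation $(A\cup A',B')$, contradicting the minimality of $|Y|$. We obtain disjoint, connected, pairwise adjacent sets $C_y\subseteq B$, one for each $y\in Y$, with $C_y\cap Y=\{y\}$.

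Let $T$ be a group that meets $R$. We claim that $\wh T$ meets $Y$. Otherwise $\wh T\subseteq A\setminus B$, since $\wh T$ is connected. Apply Lemma~\ref{lem:clusters}(b) to $T$ and the chosen boundary vertices of the branch sets in $B\setminus A$. It gives at least $(r^2-k)/(32\Lambda^2)>k$ disjoint paths. The double of one of them avoids $Y$ and meets both $A\setminus B$ and $B\setminus A$, which is impossible.

Hence every vertex of $\wh T\cap A$ can reach $Y$ inside $\wh T\cap A$: follow a path in $\wh T$ until it first meets $Y$. Partition $\wh T\cap A$ into connected sets with one vertex $y\in Y$ each, and add each set to its $C_y$. Do this for all groups that meet $R$. The enlarged sets are disjoint and cover $R$. The part of each set in $A$ lies in the double of a single group, and $R\subseteq A$.
\end{proof}

The essential point of the next lemma is that the degree bound does not involve $r$.

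\begin{lemma}\label{lem:cells}
The clusters can be merged into connected \emph{districts} of at most $\Lambda^2D$ clusters each, and there is a multigraph $Q$ with a model in $\wh U$, whose branch sets we call \emph{cells}, such that the following hold.
\begin{enumerate}
\item[(a)] Each cell projects into one district. Each district has between $1$ and $2\Lambda^4r$ cells.
\item[(b)] $Q$ has between $2r$ and $2n$ vertices and degrees at most $\Lambda^{13}$, and $\delta_Q(S)\ge\min\{r,|S|,|\bar S|\}$ for all $S$.
\item[(c)] Choose one cell in each district. For a set $S$ of cells, let $U_S$ be the union of the districts whose chosen cell is in $S$. Then $\delta(U_S)\le D^2\delta_Q(S)$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Districts.} Call a union of clusters light if its weight is less than $\Gamma$, and heavy otherwise. Starting from the clusters, merge two adjacent light sets for as long as possible. A resulting heavy set is either a cluster, already divided into groups, or a merged set of weight less than $2\Gamma$, which we regard as one group.

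Each remaining light set $X$ has only heavy neighbors. Let it choose one of its boundary edges uniformly and independently, and attach itself to the group at the other end. By Lemma~\ref{lem:clusters}(a), $\delta(X)\ge\mu(X)/2$. So the expected weight attached to a group is at most $4\Lambda\Gamma$. Each summand is at most $\Gamma$, so by the Chernoff bound some choice attaches weight at most $\Lambda^2\Gamma/2$ to every group.

A district is a heavy set together with the light sets attached to its groups. Its weight is at most $\Lambda^2D$. It therefore has at most $\Lambda^2D$ clusters, and there are at least $D/\Lambda^2\ge2r$ districts. A group together with its attached sets is incident with at most $\Lambda^2\Gamma$ edges to other districts.

\emph{Sampling.} By Lemma~\ref{lem:clusters}(a), contracting the districts gives a multigraph with minimum cut at least $\Gamma/2$. Sample its edges with probability $p=\Lambda^2/\Gamma$. By Fact~\ref{f:cuts} and the Chernoff bound, there is a sample that keeps at least a $p/2$ fraction of every cut, and has at most $2\Lambda^4$ edges at any group together with its attached sets.

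For a set $T$ of districts, let $\delta'(T)$ count the sampled edges leaving it, and let $g(T)$ count its groups. Since $\mu(T)\ge\Gamma g(T)$, Lemma~\ref{lem:clusters}(a) gives
\begin{equation}\label{eq:sample}
\delta'(T)\ge\min\{r,\ g(T),\ g(\bar T)\}.
\end{equation}

\emph{Cells.} A district with one group becomes one cell. Otherwise its heavy set is a cluster $Z$, and we give each sampled edge at the district a \emph{port} in $Z$. If the edge ends in $Z$, the port is that end. If it ends in an attached light set, the port is the vertex at which that set is attached. Apply Lemma~\ref{lem:open} to the set of ports, and discard the sets that contain no port. Add each light set that contains an end of a sampled edge to the set containing its port. These are the cells of the district.

Every sampled edge now joins two cells. Every cell is incident with between $1$ and $2\Lambda^4$ sampled edges, and a set $T$ of districts has at most $2\Lambda^4g(T)$ cells. This proves (a). Let $Q_0$ consist of the sampled edges and a standard expander on the cells of each district. The cells of a district are pairwise adjacent, so the cells form a model of $Q_0$.

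Let $S$ be a set of cells and put $x=\delta_{Q_0}(S)$. Let $T$ be the set of districts with more than half their cells in $S$. By expansion inside districts, $S$ differs from the set of cells of $T$ in at most $x$ cells. Hence
\[
\delta'(T)\le3\Lambda^4x,\qquad |S|\le x+2\Lambda^4g(T),\qquad|\bar S|\le x+2\Lambda^4g(\bar T).
\]
With \eqref{eq:sample}, these give $\min\{r,|S|,|\bar S|\}\le7\Lambda^8x$. Let $Q$ have $7\Lambda^8$ parallel copies of each edge of $Q_0$. Then (b) holds.

For (c), a sampled edge leaving $U_S$ either crosses $S$, or has an end in a district whose cells are split by $S$. A split district has at most $2\Lambda^4r$ sampled edges, and at least one of its expander edges crosses $S$. Thus $\delta(U_S)\le(2/p)\cdot2\Lambda^4r\cdot\delta_Q(S)\le D^2\delta_Q(S)$.
\end{proof}

\subsection{Switches}\label{sec:switches}

\begin{lemma}\label{lem:switch}
Let $Q$ satisfy Lemma~\ref{lem:cells}(b), with $r$ a sufficiently large power of $\Lambda$. Then $V(Q)$ can be partitioned into connected blocks of size at most $\pL$, and the blocks into at least two switches of pairwise adjacent blocks, so that the following holds. There is a matching of adjacent blocks, whose edges we call \emph{links}, such that the multigraph $J$ that the links form on the switches is $\Lambda^{12}$-edge-connected, and $\delta_Q(S)\le\pL\delta_J(S)$ for every union $S$ of switches.
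\end{lemma}

\begin{proof}
Put $d=\omega=\Lambda^{13}$, $\psi=1/(4\Lambda)$ and $\ell=\Lambda^{30}$. Each switch will have $\omega$ blocks. No hidden exponent in this proof depends on $r$.

\emph{Finding expanders.} Take a maximal family of disjoint sets $X\subseteq V(Q)$, each of size at least $r$ and inducing a $\psi$-expander. Let $R$ be the set of remaining vertices. We claim that
\begin{equation}\label{eq:rest}
\delta_Q(S)\ge|S|/2\qquad\text{for all }S\subseteq R.
\end{equation}
Split $S$ repeatedly along cuts that violate $\psi$-expansion. Charging each cut to its smaller side shows that at most $\psi|S|\log 2n\le|S|/4$ edges are cut. By maximality, each final piece $P$ has fewer than $r$ vertices, so $\delta_Q(P)\ge|P|$. Summing gives $|S|\le\delta_Q(S)+|S|/2$, which is \eqref{eq:rest}. In particular the family is nonempty.

\emph{Finding cliques.} For each $X$ in the family, let
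\[
n_X=\omega\Big\lfloor\frac{|X|}{\Lambda\omega^3\ell^2}\Big\rfloor.
\]
We require $r\ge\Lambda\omega^3\ell^2$, so that $n_X\ge|X|/\pL$. Partition a set of $n_X$ vertices into cliques of size $\omega$, and add a standard expander $E_X$ on all of them. Let $F$ be the underlying simple graph; its degrees are at most $2\omega$. We find a model of $F$ in $Q[X]$ with small branch sets.

Consider the walk on $X$ that takes each incident edge of $Q[X]$ with probability $1/(2d)$, and otherwise stays put. It is symmetric and lazy. By Cheeger's inequality its spectral gap is at least $\psi^2/(8d^2)$. So after $\ell-1$ steps all transition probabilities are at least $1/(2|X|)$.

Obtain $F'$ by subdividing every edge of $F$ twice. Map the vertices of $F'$ to independent uniform vertices of $X$. For each edge of $F'$, independently draw a walk of $\ell-1$ steps conditioned to join the images of its ends. Any trajectory is at most twice as likely as it is for the stationary walk. So each of these walks visits a given vertex with probability at most $2\ell/|X|$.

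For two edges of $F'$ with no common end, the walks are independent, and they meet with probability at most $4\ell^2/|X|$. This event is independent of the family of such events whose edges avoid all four ends. As $F'$ has at most $3\omega n_X$ edges, at most $8\omega\cdot3\omega n_X\le24|X|/(\Lambda\ell^2)$ events lie outside that family. By the Lov\'asz Local Lemma, there is an outcome in which edges with no common end have disjoint walks.

For $i\in V(F)$, let $B_i$ be the union of the walks of the edges of $F'$ at $i$. These sets are connected and disjoint. For an edge $ij$ of $F$, the walk of its middle third meets $B_i$ and $B_j$. It meets no other $B_k$ and no other middle walk. Take a $B_i$--$B_j$ path inside it whose interior avoids both sets, and add the interior to $B_i$. This gives a model of $F$ whose branch sets have size at most $4\omega\ell$.

\emph{Growing blocks.} Let $W$ be the union of all branch sets, over all $X$, and let $S$ avoid $W$. At least $\psi\min\{|S\cap X|,n_X\}\ge|S\cap X|/\pL$ edges of $Q[X]$ leave $S$. Hence $|S\setminus R|\le\pL\delta_Q(S)$. Also, by \eqref{eq:rest},
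\[
|S\cap R|\le2\delta_Q(S\cap R)\le2\delta_Q(S)+2d\,|S\setminus R|.
\]
So $\delta_Q(S)\ge|S|/\pL$, and Fact~\ref{f:confluent} applies. Enlarge each branch set by the parts that contain its vertices. The resulting blocks partition $V(Q)$ and have size at most $\pL$. Let $d_1=\pL$ bound the number of edges leaving a block. The cliques of size $\omega$ are the switches.

The \emph{territory} of $X$ is the union of its $n_X$ blocks. We now fix $r$ so large that $r\ge\omega d_1^3$ and every $n_X\ge\omega d_1^3$. This is possible because $d_1$ does not depend on $r$, and $n_X\ge r/\pL$. Every cut of $Q$ that splits no territory then has at least $\omega d_1^3$ edges.

\emph{Choosing links.} Define a weighted multigraph $J^*$ on the switches. It has the edges of each $E_X$ that join different switches, with weight $1$, and the edges of $Q$ that join different territories, with weight $d_1^{-3}$. Every edge of $J^*$ comes from a pair of adjacent blocks.

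A cut that splits a territory has at least $\omega$ of its blocks on each side, so it contains at least $\omega$ edges of $E_X$. Any other cut has weight at least $\omega$ by the choice of $r$. Thus $J^*$ has minimum cut at least $\omega$. Furthermore,
\begin{equation}\label{eq:star}
\delta_Q(S)\le d_1^3\,\delta_{J^*}(S).
\end{equation}
This is clear for edges between territories. A crossing edge within the territory of $X$ has an end on the side with fewer of its blocks. The number of those blocks is at most the number of crossing edges of $E_X$, and each is left by at most $d_1$ edges.

Let each block independently select at most one of its edges in $J^*$. It selects each edge of weight $1$ with probability $1/(2d_0)$, and each other edge with probability $1/(2d_1)$. An edge is a link if both its blocks select it. The links form a matching.

Consider a cut of $J^*$ of weight $y$. If it has at least $y/2$ edges of weight $1$, then at least $y/(4d_0)$ of them share no block. These become links independently, each with probability $1/(4d_0^2)$. Otherwise the cut has at least $yd_1^3/2$ edges between territories, and at least $yd_1^2/4$ of them share no block. These become links independently, each with probability $1/(4d_1^2)$. In both cases the cut receives at least $y/(32d_0^3)$ links, except with probability $e^{-\Omega(y)}$.

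By Fact~\ref{f:cuts}, some outcome has $\delta_J(S)\ge\delta_{J^*}(S)/(32d_0^3)$ for all $S$. This gives edge connectivity at least $\omega/(32d_0^3)\ge\Lambda^{12}$, and with \eqref{eq:star} it gives the bound on $\delta_Q$.
\end{proof}

\subsection{Lanes}\label{sec:lanes}

Since the links form a matching, edge-disjoint paths in $J$ use disjoint sets of blocks. We find such paths one at a time. The difficulty is to prevent the earlier paths from using up a cut.

\begin{lemma}\label{lem:lanes}
Let $J$ be a $\Lambda^6$-edge-connected multigraph with at most $n$ edges. Let $F$ be a multigraph on the same vertices with $\delta_F(S)\le\Lambda^{-8}\delta_J(S)$ for all $S$. Then $J$ has edge-disjoint paths joining the ends of all the edges of $F$.
\end{lemma}

\begin{proof}
By the theorem of Nash-Williams and Tutte, $J$ has at least $\Lambda^6/3$ edge-disjoint spanning trees. For each such tree $T$, let $T'$ be its centroid tree: delete a centroid, recurse on the remaining components, and join the centroid to their centroids. The depth of $T'$ is at most $\Lambda$. The edges of $T'$ at any one depth correspond to edge-disjoint paths of $T$, so $\delta_{T'}(S)\le\Lambda\delta_T(S)$.

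Write $L_J$, $L_{T'}$ and $L_e$ for the Laplacians of $J$, of $T'$ and of a single edge $e$. Let $M=L_J+\sum_TL_{T'}$. Then
\begin{equation}\label{eq:M}
\mathbf 1_S^{\top}M\mathbf 1_S\le2\Lambda\,\delta_J(S).
\end{equation}
Each $T'$ has diameter at most $2\Lambda$, so Cauchy--Schwarz gives $L_e\preceq2\Lambda L_{T'}$ for every $e\in E(J)$. Averaging over the trees gives $L_e\preceq6\Lambda^{-5}M$. On the space orthogonal to the constant vectors, put $A_e=M^{-1/2}L_eM^{-1/2}$, and write $A(P)=\sum_{e\in P}A_e$ for an edge set $P$. Then
\[
0\preceq A_e\preceq6\Lambda^{-5}I,\qquad A(E(J))\preceq I.
\]

Let $p=\Lambda^{-3}$, let $O$ be the set of edges used so far, and define
\[
\Phi=\operatorname{tr}\exp\big(A(O)/(2p)\big).
\]
We show that when $j$ edges of $F$ remain, one of them can be routed in $J-O$ while $\Phi$ grows by a factor of at most $1+1/j$. The lemma follows by induction.

Suppose the earlier steps had this property. Initially $\Phi\le n$, and $F$ has at most $n$ edges. So now $\Phi\le n\prod_{i\le n}(1+1/i)=n(n+1)$, which implies
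\[
A(O)\preceq2p\ln\big(n(n+1)\big)\,I\preceq I/(4\Lambda).
\]
By \eqref{eq:M}, $O$ contains at most half the edges of any cut of $J$.

Sample the edges of $J-O$ with probability $p$. By Facts~\ref{f:cuts} and~\ref{f:matrix}, some outcome $J'$ satisfies
\[
\delta_{J'}(S)\ge\tfrac p4\,\delta_J(S)\quad\text{for all }S,\qquad A(E(J'))\preceq2pI.
\]
By Fact~\ref{f:route}, the $j$ remaining edges of $F$ can be routed fractionally in $J'$ with congestion $O(\Lambda\cdot\Lambda^{-8}/p)=O(\Lambda^{-4})$, which is at most $p$.

Choose one of them uniformly, and choose a path $P$ according to its flow. Let $Y=A(P)/(2p)$. Since $P\subseteq E(J')$, we have $0\preceq Y\preceq I$, and hence $e^Y\preceq I+2Y$. Each edge is in $P$ with probability at most $p/j$, so $\mathbb EY\preceq I/(2j)$. By the Golden--Thompson inequality, the expected new potential is at most
\[
\operatorname{tr}\big(e^{A(O)/(2p)}\,\mathbb Ee^Y\big)\le(1+1/j)\,\Phi.
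\]
Some choice attains this bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:structure}]
We use the clusters of Section~\ref{sec:clusters}, and we have already dealt with the case $\mu(U)\le D^2$. Apply Lemma~\ref{lem:switch} to the multigraph $Q$ of Lemma~\ref{lem:cells}. Replacing vertices of $Q$ by their cells turns the blocks into disjoint connected subsets of $\wh U$. There are at most $2|U|$ blocks, so $J$ has at most $|U|$ edges.

Sample the edges of $J$ with probability $\Lambda^{-10}$. By Fact~\ref{f:cuts}, some outcome $N$ satisfies
\[
\tfrac12\Lambda^{-10}\delta_J(S)\le\delta_N(S)\le2\Lambda^{-10}\delta_J(S)\qquad\text{for all }S.
\]
Let $F$ have $\Lambda$ copies of each edge of $N$, and apply Lemma~\ref{lem:lanes}. For each resulting path, take the union of the blocks at the ends of its links. This union is connected, because consecutive links end in a common switch. The unions are disjoint, because the links form a matching. They are the lanes.

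Choose one cell in each district. The home of a cluster is the block containing the chosen cell of its district. Its access set is the union of all districts that have a cell in this block. The access set is connected, and contains both the cluster and the projection of its home.

A district has at most $\pL$ clusters and cells, and a block has at most $\pL$ cells. This gives (B1). Finally, Lemmas~\ref{lem:cells}(c) and~\ref{lem:switch} give, for every set $S$ of switches,
\[
\delta(U_S)\le D^2\delta_Q(S)\le\pL\delta_J(S)\le\pL\delta_N(S),
\]
which is (B2).
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{AO} N. Anari and S. Oveis Gharan. Effective-resistance-reducing flows, spectrally thin trees, and asymmetric TSP. In \emph{FOCS}, 2015.

\bibitem{AAFPW} J. Aspnes, Y. Azar, A. Fiat, S. Plotkin, and O. Waarts. On-line routing of virtual circuits with applications to load balancing and machine scheduling. \emph{J. ACM}, 44(3), 1997.

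\bibitem{AAM} B. Awerbuch, Y. Azar, and A. Meyerson. Reducing truth-telling online mechanisms to online optimization. In \emph{STOC}, 2003.

\bibitem{AAP} B. Awerbuch, Y. Azar, and S. Plotkin. Throughput-competitive on-line routing. In \emph{FOCS}, 1993.

\bibitem{AGLR} B. Awerbuch, R. Gawlick, T. Leighton, and Y. Rabani. On-line admission control and circuit routing for high performance computing and communication. In \emph{FOCS}, 1994.

\bibitem{ABLV} Y. Azar, N. Buchbinder, R. Levin, and O. Vardi. Competitive bundle trading. arXiv:2507.23047, 2025.

\bibitem{AzarRegev} Y. Azar and O. Regev. Combinatorial algorithms for the unsplittable flow problem. \emph{Algorithmica}, 44(1), 2006.

\bibitem{BFL} Y. Bartal, A. Fiat, and S. Leonardi. Lower bounds for on-line graph problems with application to on-line circuit and optical routing. In \emph{STOC}, 1996.

\bibitem{CCEL} P. Chalermsook, J. Chuzhoy, A. Ene, and S. Li. Approximation algorithms and hardness of integral concurrent flow. In \emph{STOC}, 2012.

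\bibitem{CE} C. Chekuri and A. Ene. Poly-logarithmic approximation for maximum node disjoint paths with constant congestion. In \emph{SODA}, 2013.

\bibitem{CKS} C. Chekuri, S. Khanna, and F. B. Shepherd. The all-or-nothing multicommodity flow problem. \emph{SIAM J. Comput.}, 42(4), 2013.

\bibitem{CKS05} C. Chekuri, S. Khanna, and F. B. Shepherd. Multicommodity flow, well-linked terminals, and routing problems. In \emph{STOC}, 2005.

\bibitem{Chen} J. Chen, R. Kleinberg, L. Lov\'asz, R. Rajaraman, R. Sundaram, and A. Vetta. (Almost) tight bounds and existence theorems for single-commodity confluent flows. \emph{J. ACM}, 54(4), 2007.

\bibitem{Chu} J. Chuzhoy. Routing in undirected graphs with constant congestion. In \emph{STOC}, 2012.

\bibitem{CL} J. Chuzhoy and S. Li. A polylogarithmic approximation algorithm for edge-disjoint paths with congestion 2. In \emph{FOCS}, 2012.

\bibitem{EW} J. Erde and D. Wei{\ss}auer. A short derivation of the structure theorem for graphs with excluded topological minors. arXiv:1807.01119, 2018.

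\bibitem{HLSW} B. Haeupler, Y. Long, T. Saranurak, and S. Wang. Length-constrained directed expander decomposition and length-constrained vertex-capacitated flow shortcuts. arXiv:2503.23217, 2025.

\bibitem{HKLR} M. Hajiaghayi, R. Kleinberg, T. Leighton, and H. R\"acke. Oblivious routing on node-capacitated and directed graphs. In \emph{SODA}, 2005.

\bibitem{HO} N. Harvey and N. Olver. Pipage rounding, pessimistic estimators and matrix concentration. In \emph{SODA}, 2014.

\bibitem{Karger} D. Karger. Random sampling in cut, flow, and network design problems. \emph{Math. Oper. Res.}, 24(2), 1999.

\bibitem{KRV} R. Khandekar, S. Rao, and U. Vazirani. Graph partitioning using single commodity flows. \emph{J. ACM}, 56(4), 2009.

\bibitem{KR} J. Kleinberg and R. Rubinfeld. Short paths in expander graphs. In \emph{FOCS}, 1996.

\bibitem{KT} J. Kleinberg and \'E. Tardos. Disjoint paths in densely embedded graphs. In \emph{FOCS}, 1995.

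\bibitem{LLR} N. Linial, E. London, and Y. Rabinovich. The geometry of graphs and some of its algorithmic applications. \emph{Combinatorica}, 15(2), 1995.

\bibitem{Racke} H. R\"acke. Minimizing congestion in general networks. In \emph{FOCS}, 2002.

\bibitem{RT} P. Raghavan and C. Thompson. Randomized rounding: a technique for provably good algorithms and algorithmic proofs. \emph{Combinatorica}, 7(4), 1987.

\bibitem{RZ} S. Rao and S. Zhou. Edge disjoint paths in moderately connected graphs. \emph{SIAM J. Comput.}, 39(5), 2010.

\bibitem{RW} B. Reed and D. Wood. Polynomial treewidth forces a large grid-like-minor. \emph{European J. Combin.}, 33(3), 2012.

\bibitem{RS} N. Robertson and P. Seymour. Graph minors XIII. The disjoint paths problem. \emph{J. Combin. Theory Ser. B}, 63(1), 1995.

\bibitem{Thomason} A. Thomason. An extremal function for contractions of graphs. \emph{Math. Proc. Cambridge Philos. Soc.}, 95(2), 1984.

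\bibitem{Tropp} J. Tropp. User-friendly tail bounds for sums of random matrices. \emph{Found. Comput. Math.}, 12(4), 2012.

\end{thebibliography}

\end{document}
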